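# Cutoff and exact time scales in noncooperative kinetically constrained lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an arbitrary noncooperative kinetically constrained lattice gas on a box of side $L$ in $\mathbb Z^d$, with reservoirs on the boundary. We prove that it has cutoff at time $\frac d{2\lambda}L^2\log L$ and that its relaxation time is asymptotic to $L^2/\lambda$. Here $\lambda$ is the principal Dirichlet eigenvalue of the diffusion operator given by the Green–Kubo formula. We also find the exact exponent and prefactor of $\lambda$ at small vacancy density.

## 1. Introduction

Kinetically constrained lattice gases are simple models of dense liquids near the glass transition [KA, RS]. Particles hop on $\mathbb Z^d$, at most one per site, and a hop is permitted only if enough nearby sites are empty. The equilibrium measure is a product measure with vacancy density $q$. The dynamics, however, becomes very slow when $q$ is small.

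An example to keep in mind is the one dimensional model of Bertini and Toninelli [BT], in which $x$ and $x+1$ may be exchanged when $x-1$ or $x+2$ is empty. A lone vacancy is stuck, but two nearby vacancies can travel together through any environment. Models with such a *mobile cluster* are called *noncooperative*.

Shapira [S1] developed the general theory of these models. He showed that the diffusion matrix $D$ is positive definite, and that on a box of side $L$ with reservoirs the relaxation time is at most $Cq^{-N-1}L^2$, where $N$ is the size of a mobile cluster. These bounds do not say how the two quantities are related, or how long it takes to reach equilibrium from a given configuration. They also leave open the true power of $q$, which is the first question asked in [S1]. We determine these time scales for all noncooperative models, in every dimension.

The main result concerns the *mixing time* $t_{\rm mix}(\varepsilon)$, after which the law of the process is within total variation distance $\varepsilon$ of equilibrium, whatever the initial configuration. Let $\lambda$ be the lowest Dirichlet eigenvalue of $-\nabla\cdot D\nabla$ on the unit cube. Theorem 6.1 states that for every $q,\varepsilon\in(0,1)$,
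$$t_{\rm mix}(\varepsilon)\sim\frac{d}{2\lambda}L^2\log L\qquad(L\to\infty).$$
The right hand side does not depend on $\varepsilon$, so there is a *cutoff*.

For simple exclusion, cutoff was proved by Lacoin in dimension one [L]. Reservoirs are treated in [GJMM, Sa], and closed systems in higher dimension in [C, HKS]. In these works the exchange rates do not depend on the configuration, so the mean density solves a closed linear equation. Constrained gases have no such equation. They are not attractive, they are in general not gradient, and their rates vanish on large sets of configurations. To our knowledge, the best earlier bound was $t_{\rm mix}=O(L^2\log L)$, which follows from the logarithmic Sobolev inequality proved in [BT] for two specific models.

The second result, Theorem 7.1, concerns the *relaxation time*:
$$t_{\rm rel}\sim L^2/\lambda\qquad(L\to\infty).$$
The third, Theorem 8.1, describes the slowing down at high density:
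$$\lambda\sim\lambda_*\,q^{N_*-1}\qquad(q\to0).$$
Here $N_*$ is the least number of vacancies that can travel arbitrarily far in an otherwise full lattice, and $\lambda_*>0$ is computed from a finite graph. That the smallest mobile groups govern the dynamics is a familiar heuristic in the physics literature [RS]. For the two dimensional model of [BT], the factor $q^{-5}$ of [S1] is replaced by $(4\pi^2q)^{-1}$.

The proof starts from Varadhan's idea [V, FUY] of writing the current as a discrete gradient, plus a term in the range of the generator, plus a small error. The usual proofs of this decomposition, and the recent one in [FGW], require rates bounded from below. We prove a version in which the error is *exactly* the divergence of a small local flow along allowed exchanges. Such an error can be controlled by the entropy production even if the configuration has large blocked regions.

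The decomposition yields approximate eigenfunctions of the generator, in the spirit of Wilson's method [W]. Their second moments and the relative entropy satisfy a closed system of differential inequalities, from which both bounds on the mixing time follow. The relative entropy method was used for cutoff in [GJMM], and our estimate of the entropy is a two-scale inequality as in [GOVW].

### 1.1. Structure of the paper

Section 2 defines the models. Section 3 derives functional inequalities from the multistep moves of [S1]. Section 4 decomposes the current, and Section 5 constructs the approximate eigenfunctions. Sections 6, 7 and 8 treat the mixing time, the relaxation time and the limit $q\to0$. We end with some questions.

## 2. The model

### 2.1. Notation

- We write $[L]=\{1,\dots,L\}$ and $Q_k=\{-k,\dots,k\}^d$. Distances are in the supremum norm. An *edge* is an unordered pair $b$ of neighboring sites, and $b_\alpha=\{0,e_\alpha\}$.
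- A site $x$ is *empty* in $\eta\in\{0,1\}^{\mathbb Z^d}$ if $\eta(x)=0$. The configuration $\eta^{x,y}$ is obtained by exchanging two sites, and $\eta^x$ by flipping one. We set $\nabla_{x,y}g=g(\eta^{x,y})-g(\eta)$ and $\nabla_xg=g(\eta^x)-g(\eta)$. For an edge we write $\eta^b$ and $\nabla_b$, and $\nabla_\alpha=\nabla_{b_\alpha}$.
- The translation $\tau_x$ acts on functions and sends $\eta(0)$ to $\eta(x)$. For a local function $F$, the formal sum $\Sigma F=\sum_x\tau_xF$ has well defined gradients.
- The measure $\mu$ is the product measure with vacancy density $q\in(0,1)$. We set $\chi=q(1-q)$ and $\bar\eta(x)=\eta(x)-(1-q)$. The products $\prod_{x\in A}\bar\eta(x)$ form an orthogonal basis of $L^2(\mu)$, and $|A|$ is called the *degree*. The $L^2(\mu)$ norm is $\|\cdot\|$, and $\mathcal F_V$ is the $\sigma$-field generated by the sites of $V$.

Constants $C$ depend on the model and on $q$, unless stated otherwise. Constants $K$ may also depend on the accuracy parameters and auxiliary functions fixed so far. Neither depends on the size of a box or on the function being estimated.

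### 2.2. Kinetically constrained lattice gases

The generator on $\mathbb Z^d$ is $\mathcal L=\sum_bc_b\nabla_b$, each edge being counted once. We write $c_\alpha=c_{b_\alpha}$ and assume the following.

1. The rates are translation covariant and take values in $\{0\}\cup[1,c_{\max}]$.
2. The rate $c_b$ depends only on sites within distance $R$ of $b$, and not on the two sites of $b$.
3. If $c_b(\eta)>0$, this remains true after emptying any sites.
4. The model is noncooperative (Definition 3.1).

This includes all noncooperative models of [S1]. It also includes strictly positive rates satisfying 1 and 2.

On $\Lambda=[L]^d$ we evaluate the rates with all outside sites empty, and add reservoirs on the set $\partial\Lambda$ of sites with a neighbor outside $\Lambda$:
$$\mathcal L_{\rm r}=\sum_{b\subset\Lambda}c_b\nabla_b+\sum_{x\in\partial\Lambda}c_x\nabla_x,\qquad c_x=q\eta(x)+(1-q)(1-\eta(x)).$$
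This generator is reversible with respect to $\mu$. We use the Dirichlet forms
$$\mathcal D_{\rm r}(g)=-\mu[g\mathcal L_{\rm r}g],\qquad\mathcal D_V(g)=\tfrac12\sum_{b\subset V}\mu[c_b(\nabla_bg)^2].$$

The diffusion matrix is the symmetric matrix given by
$$u\cdot Du=\frac1{2\chi}\inf_{F\text{ local}}\sum_{\alpha=1}^d\mu\Big[c_\alpha\big(u_\alpha(\eta(0)-\eta(e_\alpha))+\nabla_\alpha\Sigma F\big)^2\Big].\tag{2.1}$$
It is positive definite ([S1], see also Claim 4.3). For a nonnegative symmetric matrix $A$ let
$$\lambda(A)=\inf\Big\{\int\nabla\phi\cdot A\nabla\phi\ :\ \phi\in C_c^\infty((0,1)^d),\ \int\phi^2=1\Big\},$$
and put $\lambda=\lambda(D)$.

### 2.3. Examples

**Example 2.1.** In the Bertini–Toninelli models, for $d=1$ or $2$, the edge $\{x,x+e_\alpha\}$ has rate $1$ if $x-e_\alpha$ or $x+2e_\alpha$ is empty, and rate $0$ otherwise. A cube of side $2$ is a mobile cluster [S1].

## 3. Multistep moves

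A *multistep move* is a finite sequence of edges $b^1,\dots,b^T$, exchanged in this order. In the terminology of [S1], all our moves are deterministic. A move is *allowed* from $\eta$ if each exchange has positive rate when it is performed. It is *compatible* with the permutation $\sigma$ obtained by composing the transpositions.

Exchanges preserve $\mu$, so a move allowed on an event $E$ satisfies
$$\mu\big[1_E\,(g(\sigma\eta)-g(\eta))^2\big]\le T\sum_{t=1}^T\mu\big[c_{b^t}(\nabla_{b^t}g)^2\big].\tag{3.1}$$
If a move is allowed whenever $A$ is empty, its reversal is allowed whenever $\sigma(A)$ is empty.

**Definition 3.1** ([S1]). The model is *noncooperative* if there are a nonempty finite set $\mathcal C$ and an integer $l$ such that, for every $e\in\{\pm e_1,\dots,\pm e_d\}$, the following moves exist and are allowed whenever $\mathcal C$ is empty:

- a *translation move* inside $Q_l$, whose permutation sends each $y\in\mathcal C$ to $y+e$;
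- an *exchange move* inside $Q_l\cup\{(l+1)e\}$, compatible with the transposition $(le,(l+1)e)$.

Necessarily $\mathcal C\subset Q_{l-1}$. We denote the translates of these moves by $\mathrm{Tr}_e(z)$ and $\mathrm{Ex}_e(z)$. The next two lemmas follow the construction of [BT] and [S1, Section 4].

**Lemma 3.2.** *For $m\ge1$ there is a move compatible with $(x,x+me)$ and allowed whenever $x-le+\mathcal C$ is empty. It has at most $Cm$ steps, stays within distance $2l+1$ of the segment $[x,x+me]$, and uses each edge at most $C$ times.*

*Proof.* Let $z_i=x+(i-l)e$. Apply $\mathrm{Ex}_e(z_i)$ and then $\mathrm{Tr}_e(z_i)$, for $i=0,\dots,m-2$. The first move swaps $x+ie$ with $x+(i+1)e$, and the second does not touch $x+(i+1)e$. The resulting permutation sends $x$ to $x+(m-1)e$, fixes $x+me$, and brings the cluster to $z_{m-1}$. Apply $\mathrm{Ex}_e(z_{m-1})$ and reverse the preceding steps. ∎

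**Lemma 3.3.** *For every $m\ge1$ and every $g$ on $\{0,1\}^\Lambda$,*
$$\sum_{x\in\Lambda:\ \operatorname{dist}(x,\Lambda^c)\le m}\mu[(\nabla_xg)^2]\le Cm^2\,\mathcal D_{\rm r}(g).\tag{3.2}$$

*Proof.* Let $k=\operatorname{dist}(x,\Lambda^c)$ and choose $e$ with $\bar x=x-ke\notin\Lambda$. Extend $\eta$ by the value $1-\eta(x)$ at $\bar x$ and by $0$ at all other outside sites. Apply the move of Lemma 3.2 compatible with $(\bar x,x)$.

Restricted to $\Lambda$, each step is an allowed exchange (by assumption 3), a flip on $\partial\Lambda$, or nothing. The final configuration is $\eta^x$. Since we used the nearest face, the move involves at most $C$ outside sites. Hence the map from $\eta$ to the configuration in $\Lambda$ at a given step is at most $C$-to-one, and changes $\mu(\eta)$ by a bounded factor.

The bound (3.1) therefore holds up to a constant, with reservoir terms included. Each move has at most $Cm$ steps. Each edge or boundary site is used at most $Cm$ times by all the moves together. ∎

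Write $\operatorname{Ent}(f)=\mu[f\log(f/\mu[f])]$. The logarithmic Sobolev inequality for product measures and (3.2) give
$$\operatorname{Ent}(g^2)\le CL^2\mathcal D_{\rm r}(g).\tag{3.3}$$

We next consider a cube $B$ of large side $n$, without reservoirs. Let $B^+$ be the concentric cube of side $7n$. Let $\mathcal G_B$ be the event that, for each $\alpha$, the set $z+\mathcal C$ is empty for at least $\frac12q^{|\mathcal C|}n^d$ sites $z\in B-2ne_\alpha$. This event depends only on $B^+\setminus B$. By Hoeffding's inequality, $\mu[\mathcal G_B^c]\le e^{-n^d/C}$.

**Lemma 3.4.** *For every local $g$,*
$$\frac1{|B|}\sum_{x,y\in B}\mu\big[1_{\mathcal G_B}(\nabla_{x,y}g)^2\big]\le Cn^2\mathcal D_{B^+}(g).$$

*Proof.* Take $x,\,x+me_\alpha\in B$ with $m\geq 1$, and $z\in B-2ne_\alpha$. Translate the cluster from $z$ to $x-le_\alpha$, adjusting the coordinates one at a time and the coordinate $\alpha$ last. This touches only sites $w$ with $w_\alpha<x_\alpha$. Apply Lemma 3.2 and reverse the translations. We obtain a move of at most $Cn$ steps, compatible with $(x,x+me_\alpha)$.

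An edge used by this move determines, up to $C$ choices, $d-1$ of the $2d+1$ coordinates of $(z,x,m)$. So each edge is used at most $Cn^{d+2}$ times in total. Sum (3.1) over $(z,x,m)$, and recall that on $\mathcal G_B$ at least $n^d/C$ choices of $z$ are available. This gives
$$\sum_{x,m}\mu\big[1_{\mathcal G_B}(\nabla_{x,x+me_\alpha}g)^2\big]\le Cn^3\mathcal D_{B^+}(g).$$
By changing coordinates one at a time, a general transposition in $B$ is a product of at most $2d-1$ transpositions parallel to the axes. Each of these is used by at most $Cn^{d-1}$ pairs, and preserves both $\mu$ and $\mathcal G_B$. ∎

Let $\nu$ be the uniform measure on configurations with $j$ particles in $B$. It is known that $\operatorname{Var}_\nu g\le\frac C{|B|}\sum_{x,y\in B}\nu[(\nabla_{x,y}g)^2]$ with $C$ universal [DS]. The same bound holds for $\operatorname{Ent}_\nu(g^2)$ with an extra factor $\log\frac{|B|^2}{j(|B|-j)}$ [LY].

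Let $N_B$ be the number of particles in $B$. Let $\mu_B$ and $\operatorname{Ent}_B$ denote expectation and entropy given $N_B$ and the configuration outside $B$. Let $\mathcal G_B'$ be the intersection of $\mathcal G_B$ with $\{\frac{1-q}2\le N_B/|B|\le1-\frac q2\}$. Lemma 3.4 then gives
$$\mu\big[1_{\mathcal G_B}(g-\mu_Bg)^2\big]\le Cn^2\mathcal D_{B^+}(g),\qquad\mu\big[1_{\mathcal G'_B}\operatorname{Ent}_B(g^2)\big]\le Cn^2\mathcal D_{B^+}(g).\tag{3.4}$$

## 4. Decomposition of the current

A *flow* is a $d$-tuple $r=(r_\alpha)$ of local functions with $r_\alpha(\eta^{b_\alpha})=-r_\alpha(\eta)$. We set
$$\operatorname{div}r=\sum_\alpha c_\alpha r_\alpha,\qquad\langle r,r'\rangle=\sum_\alpha\mu[c_\alpha r_\alpha r'_\alpha],\qquad\|r\|^2=\langle r,r\rangle.$$
Two examples are $\ell^u_\alpha=u_\alpha(\eta(0)-\eta(e_\alpha))$ and $(dF)_\alpha=\nabla_\alpha\Sigma F$. The current in direction $u$ is $j_u=\operatorname{div}\ell^u$. For a local function $h$ put $\hat h=\chi^{-1}\sum_x\mu[h\bar\eta(x)]$.

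**Proposition 4.1.** *For every $u\in\mathbb R^d$ and $\delta>0$ there are local functions $F,\psi_1,\dots,\psi_d$ and a flow $r$ such that*
$$j_u+\mathcal LF=\operatorname{div}r+\sum_\beta(\psi_\beta-\tau_{e_\beta}\psi_\beta),\qquad\|r\|\le\delta,\qquad|\hat\psi_\beta-(Du)_\beta|\le\delta.$$

### 4.1. Proof

#### 4.1.1. Divergences

Write $h\equiv h'$ if $h-h'=\sum_\beta(\psi_\beta-\tau_{e_\beta}\psi_\beta)$ for some local functions $\psi_\beta$. In particular $\tau_xh\equiv h$. Define
$$\operatorname{flux}(h)=-\chi^{-1}\sum_xx\,\mu[h\bar\eta(x)]\in\mathbb R^d.$$
Then $\operatorname{flux}(\tau_xh)=\operatorname{flux}(h)-\hat hx$, so the flux of $\sum_\beta(\psi_\beta-\tau_{e_\beta}\psi_\beta)$ is $(\hat\psi_\beta)_\beta$.

Call $h$ a *divergence* if it is a finite sum $\sum_bc_b\omega_b$, where $\omega_b$ is local and changes sign when $b$ is exchanged. In this case
$$\mu[hg]=-\tfrac12\sum_b\mu[c_b\omega_b\nabla_bg].\tag{4.1}$$
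In particular $\mu[h]=\hat h=0$, so translating a divergence does not change its flux. It follows that $\operatorname{div}dF\equiv\mathcal LF$ and that these two functions have the same flux. Also, by (4.1),
$$u\cdot\operatorname{flux}(\operatorname{div}r)=\frac1{2\chi}\langle\ell^u,r\rangle,\qquad\sum_x\mu[F\,\tau_x\operatorname{div}r]=-\tfrac12\langle r,dF\rangle.\tag{4.2}$$

**Claim 4.2.** *Let $h$ be local and $V$ finite. Suppose that $|\mu[hg]|\le A\,\mathcal D_V(g)^{1/2}$ for all local $g$. Then $h$ is a divergence, and $h\equiv\operatorname{div}r$ for a flow with $\|r\|^2\le2|V|A^2$ and $\operatorname{flux}(\operatorname{div}r)=\operatorname{flux}(h)$.*

*Proof.* Apply the Riesz representation theorem in the finite dimensional space of functions of a large box. It gives $G$ with $h=-\sum_{b\subset V}c_b\nabla_bG$ and $\mathcal D_V(G)\le A^2$. Take $r_\alpha=-\sum_x\tau_{-x}\nabla_{x+b_\alpha}G$, summed over the edges $x+b_\alpha\subset V$, and use the Cauchy–Schwarz inequality. ∎

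The next claim is a form of the zero current construction in [S1, Section 6]. See also [S2], where such flows are used to bound $D$ from below.

**Claim 4.3.** *For each $v\in\mathbb R^d$ there is a flow $r^v$ with $\operatorname{div}r^v\equiv0$ and $\operatorname{flux}(\operatorname{div}r^v)=v$.*

*Proof.* Let $\psi$ be the indicator that $\mathcal C$ is empty, and let $\sigma$ be the permutation of $\mathrm{Tr}_{e_\alpha}(0)$. Then
$$\mu[(\tau_{e_\alpha}\psi-\psi)g]=\mu[\psi\,(g(\sigma\eta)-g(\eta))].$$
By (3.1), Claim 4.2 applies to $\psi-\tau_{e_\alpha}\psi$. The flux of this function is $\hat\psi e_\alpha$, and $\hat\psi=-|\mathcal C|q^{|\mathcal C|-1}\ne0$. Take linear combinations. ∎

By (4.2), $r^v$ is orthogonal to every $dF$. Hence $\langle\ell^u+dF,r^u\rangle=2\chi|u|^2$ for all $F$, which shows again that $D$ is positive definite.

**Claim 4.4.** *Let $h$ be local with $\mu[h]=\hat h=0$, and let $\delta>0$. Then $h=h^\flat+h^\sharp$, where $h^\flat$ is a divergence and $h^\sharp$ is a centered function of a cube $Q$ with $|Q|\,\|h^\sharp\|^2\le\delta$.*

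*Proof.* Take a large cube $B$ containing the support of $h$, and put $h^\flat=1_{\mathcal G_B}(h-\mu_Bh)$. Since $\mu[h^\flat g]=\mu[h^\flat(g-\mu_Bg)]$, this is a divergence by (3.4) and Claim 4.2.

The operator $\mu_B$ averages over permutations of $B$. It sends a basis element of degree $j$ in $B$ to a function of squared norm $\chi^j/\binom{|B|}j$. The terms of $\mu_Bh$ of degree $0$ and $1$ vanish by assumption. Thus $\|h^\sharp\|^2\le K(|B|^{-2}+\mu[\mathcal G_B^c])$, and we take $Q=B^+$. ∎

#### 4.1.2. Localization

The following lemma is the main step. Its use of averaged conditional expectations is modelled on the modified Caccioppoli inequality of [GGM].

**Lemma 4.5.** *Let $r$ be a flow with $\operatorname{flux}(\operatorname{div}r)=0$, and let $\delta>0$. Suppose that $|\langle r,dF\rangle|\le\delta\|dF\|$ for all local $F$. Then $\operatorname{div}r\equiv\operatorname{div}r'$ for a flow $r'$ with $\|r'\|\le C\delta$, where $C$ does not depend on $r$.*

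*Proof.* Let $h=\operatorname{div}r$, and choose $s$ such that all $r_\alpha$ and $c_\alpha$ depend only on $Q_s$. For large $n$ put $B=Q_{3n}$ and
$$S=\frac1n\sum_{k=n+1}^{2n}\ \sum_{x\in Q_{k-s}}\tau_xh.$$
Then $S\equiv wh$ for a number $w\ge n^d$. We will show that, for $n$ large,
$$|\mu[Sg]|\le C\delta n^{d/2}\qquad\text{whenever }\mathcal D_{B^+}(g)\le1.\tag{4.3}$$
Claim 4.2 then gives $S\equiv\operatorname{div}r''$ with $\|r''\|\le C\delta n^d$, and $r'=r''/w$ is the required flow. All error terms below are uniform in $g$.

*Step 1: reduction to a function of $B$.* Let $G=\mu[1_{\mathcal G_B}(g-\mu_Bg)\mid\mathcal F_B]$. Both $1_{\mathcal G_B}$ and $\mu_Bg$ are invariant under exchanges in $B$. By (3.4) and Jensen's inequality,
$$\|G\|\le Cn,\qquad\mathcal D_{Q_{3n-R}}(G)\le1.\tag{4.4}$$
By (4.1), $\mu[Sg]=\mu[SG]+\mu[S1_{\mathcal G_B^c}g]$, and the last term is at most $K(n^d\mu[\mathcal G_B^c])^{1/2}$ in absolute value. It remains to bound $\mu[SG]$.

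*Step 2: a test function.* Let $E_k=\mu[\,\cdot\mid\mathcal F_{Q_k}]$ and $F=\frac1n\sum_{k=n+1}^{2n}E_kG$. For an edge $b$, let $U_b$ be the set of sites within distance $R$ of $b$. Put $A_b=\sqrt{c_b}\,\nabla_b$ and $E_{k,b}=\mu[\,\cdot\mid\mathcal F_{Q_k\cup U_b}]$. The operator $A_b$ is bounded and commutes with $E_{k,b}$.

If $U_b\subset Q_k$ then $E_k=E_{k,b}$. If $U_b\cap Q_k=\emptyset$ then $A_bE_k=0$. For each $b$, at most $C$ values of $k$ satisfy neither condition. Writing $\sum'$ for the sum over these values,
$$\|A_bF\|\le\|A_bG\|+\frac Cn\sum\nolimits_k'\|(E_{k,b}-E_k)G\|.$$

The operator $E_{k,b}-E_k$ projects on the basis elements indexed by sets $A$ with $\emptyset\ne A\setminus Q_k\subset U_b$. A point of $A$ of maximal norm must then lie in $U_b$, so each $A$ occurs for at most $C$ of the pairs $(k,b)$ above. Moreover $A_bF=0$ unless $b$ meets $Q_{2n}$. Using (4.4),
$$\sum_b\|A_bF\|^2\le C+Cn^{-2}\|G\|^2\le C.$$
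Consequently $\|dF\|\le\sum_b\|A_bF\|\le Cn^{d/2}$. By (4.2) and the hypothesis,
$$\Big|\sum_x\mu[F\,\tau_xh]\Big|\le C\delta n^{d/2}.$$

*Step 3: boundary terms.* The last sum equals $\mu[(S+S')G]$, where
$$S'=\frac1n\sum_{k=n+1}^{2n}\ \sum_{x\in Q_{k+s}\setminus Q_{k-s}}E_k\tau_xh.$$
We show that $\mu[S'G]=o(n^{d/2})$.

There are at most $Kn^{d-1}$ pairs $(k,x)$ for which two coordinates of $x$ exceed $k-s$ in absolute value. The corresponding terms are bounded and centered, and each is correlated with at most $K$ others. By (4.4) they contribute at most $Kn^{(d-1)/2}$.

The other terms are attached to one of the $2d$ faces. Consider the face with normal $e_1$, the others being treated in the same way. Summing first over $x_1$, its terms give $\frac1n\sum_{z\in Z}\tau_zh'$ for a set $Z\subset Q_{2n}$, with
$$h'=\sum_{j=-s+1}^s\mu\big[\tau_{je_1}h\mid\mathcal F_{\{y:\,y_1\le0\}}\big].$$
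This function is centered, and
$$\widehat{h'}=\chi^{-1}\sum_y(s-y_1)\,\mu[h\bar\eta(y)]=s\hat h+\operatorname{flux}(h)_1=0.$$
Decompose $h'$ by Claim 4.4, with an arbitrary accuracy $\delta'$. By (4.1) and (4.4), the divergence part contributes at most $Kn^{d/2-1}$ to $\mu[S'G]$. The other part contributes at most
$$\frac1n\|G\|\,(C\delta'n^d)^{1/2}\le C\sqrt{\delta'}\,n^{d/2}.$$
This proves (4.3). ∎

#### 4.1.3. Conclusion

In the Hilbert space completion of the flows, let $\bar\ell^u$ be the projection of $\ell^u$ on the orthogonal complement of all $dF$. By (2.1) and polarization, $\langle\ell^{u'},\bar\ell^u\rangle=2\chi\,u'\cdot Du$.

Choose $F$ with $\|\ell^u+dF-\bar\ell^u\|\le\delta$, and let $v$ be the flux of $\operatorname{div}(\ell^u+dF)$. By (4.2), $|v-Du|\le C\delta$. Lemma 4.5 applies to the flow $\ell^u+dF-r^v$. It yields $r$ with $\|r\|\le C\delta$ and $\operatorname{div}r\equiv j_u+\mathcal LF$. The corresponding functions $\psi_\beta$ satisfy
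$$(\hat\psi_\beta)_\beta=v-\operatorname{flux}(\operatorname{div}r)=Du+O(\delta).$$
Replacing $\delta$ by $\delta/C$ proves Proposition 4.1. ∎

## 5. Slow modes

We return to $\Lambda=[L]^d$ and speed up time by setting $\mathcal A=L^2\mathcal L_{\rm r}$. For a probability density $f$ with respect to $\mu$, let
$$H(f)=\mu[f\log f],\qquad I(f)=L^2\mathcal D_{\rm r}(\sqrt f).$$
By (3.3), $H\le CI$.

An event $\mathcal B=\mathcal B_L$ is *rare* if $\mu[\mathcal B]\le e^{-cL^d}$ for some $c>0$ and all large $L$. A function $Z$ is *$\sigma$-subgaussian* if $\mu[e^{tZ}]\le e^{\sigma^2t^2/2}$ for all $t$. The parameter $\sigma$ is subadditive in $Z$.

Suppose that $\mu[|Z|\ge y]\le2e^{-y^2/4\sigma^2}$ for all $y\geq 0$, as is the case for a $\sigma$-subgaussian function. Then $\mu[e^{Z^2/8\sigma^2}]\le3$, and the entropy inequality gives
$$\mu[fZ^2]\le C\sigma^2(H(f)+1).\tag{5.1}$$

For $\theta\in L^2((0,1)^d)$ define the fluctuation field
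$$Y(\theta)=L^{d/2}\sum_{x\in\Lambda}\bar\eta(x)\int_{(x-[0,1)^d)/L}\theta.$$
It is $\|\theta\|_2$-subgaussian by Hoeffding's lemma, and $\mu[Y(\theta)Y(\theta')]\to\chi\int\theta\theta'$. For a centered local function $h$, and $\phi$ supported in a fixed compact subset of $(0,1)^d$, put
$$S(\phi,h)=L^{-d/2}\sum_x\phi(x/L)\,\tau_xh.$$

**Claim 5.1.** *Suppose that $h$ depends on a cube $Q$ and that $|\phi|\le A$. Then $S=S(\phi,h)$ is $A|Q|^{1/2}\|h\|_\infty$-subgaussian. If $A^2|Q|\|h\|^2\le\sigma^2$ with $\sigma>0$, then $\|S\|\le C\sigma$, and there is a rare event $\mathcal B$ such that every density $f$ satisfies*
$$\mu[fS^2]\le C\sigma^2(H(f)+1)+KL^d\mu[f1_{\mathcal B}].$$

*Proof.* Split the sum into $|Q|$ sums of independent terms. The bound on $\|S\|$ follows at once. Hölder's inequality and Hoeffding's lemma give the first assertion.

Using instead $e^y\le1+y+y^2$ for $|y|\le1$, we get $\mu[e^{tS}]\le e^{\sigma^2t^2}$ for $|t|\le L^{d/2}/K$. So $\mu[|S|\ge y]\le2e^{-y^2/4\sigma^2}$ for $y\le cL^{d/2}$, with some $c>0$. Let $\mathcal B=\{|S|>cL^{d/2}\}$ and apply (5.1) to $S1_{\mathcal B^c}$. ∎

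Let $\varphi_1,\varphi_2,\dots\in H_0^1((0,1)^d)$ be an orthonormal basis of Dirichlet eigenfunctions of $-\nabla\cdot D\nabla$. They are smooth in the open cube, and their eigenvalues are $\lambda=\lambda_1<\lambda_2\le\cdots$.

**Lemma 5.2.** *Fix $i\ge1$ and $\delta\in(0,1)$. There are $\phi_i\in C_c^\infty((0,1)^d)$ with $\|\phi_i-\varphi_i\|_2\le\delta$, a constant $K$, a rare event $\mathcal B$, and for large $L$ a centered function $X_i$ on $\{0,1\}^\Lambda$, with the following properties.*

1. *The difference $X_i-Y(\phi_i)$ is $K/L$-subgaussian and bounded by $KL^{d/2-1}$.*
2. *The function $X_i$ does not depend on $\partial\Lambda$, and $\nabla_bX_i$ depends only on sites within distance $K$ of $b$. Moreover $|\nabla_bX_i|\le KL^{-d/2-1}$ and $|\nabla_xX_i|\le KL^{-d/2}$.*
3. *For every function $g$,*
$$\big|\mu[g(\mathcal AX_i+\lambda_iX_i)]\big|\le\delta\big(\|g\|^2+L^2\mathcal D_{\rm r}(g)\big)^{1/2}.\tag{5.2}$$
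4. *For every density $f$,*
$$\big|\mu[f\mathcal A(X_i^2)]+2\lambda_i\mu[fX_i^2]\big|\le\delta I(f)+K+KL^d\mu[f1_{\mathcal B}].\tag{5.3}$$

### 5.1. Proof

We drop the index from $X_i$ and $\phi_i$. Let $\epsilon>0$ be small. In this proof $C$ may depend on $i$, but not on $\epsilon$.

#### 5.1.1. Construction

Take a smooth function $0\le\zeta\le1$ that vanishes within distance $\gamma$ of the boundary of the cube and equals $1$ beyond distance $2\gamma$. Choose it with derivatives of order $j\le2$ bounded by $C\gamma^{-j}$. Let
$$\phi=\zeta\varphi_i,\qquad\theta=\nabla\cdot D\nabla\phi+\lambda_i\phi.$$
The function $\theta$ is smooth and supported in the boundary layer of width $2\gamma$. The Poincaré inequality normal to each face gives $\gamma\|\theta\|_2\le C\|\nabla\varphi_i\|_{L^2(\text{layer})}$, which tends to $0$ with $\gamma$. Fix $\gamma$ such that $\gamma\|\theta\|_2\le\epsilon$ and $\|\phi-\varphi_i\|_2\le\epsilon$. Put $A=1+\|\phi\|_{C^2}$.

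Apply Proposition 4.1 to each $u=e_\alpha$, with accuracy $\epsilon/A$. We obtain $F_\alpha$, $r^\alpha$ and $\psi_{\alpha\beta}$, and we may take $F_\alpha$ and $\psi_{\alpha\beta}$ centered. By Claim 4.4 with accuracy $(\epsilon/A)^2$,
$$\psi_{\alpha\beta}=\hat\psi_{\alpha\beta}\,\bar\eta(0)+h^\flat_{\alpha\beta}+h^\sharp_{\alpha\beta}.$$
Introduce the discrete derivatives
$$\phi^\alpha(y)=L\big(\phi(y+e_\alpha/L)-\phi(y)\big),\qquad\phi^{\alpha\beta}(y)=L\big(\phi^\alpha(y)-\phi^\alpha(y-e_\beta/L)\big),$$
and define
$$X=S(\phi,\bar\eta(0))+\frac1L\sum_\alpha S(\phi^\alpha,F_\alpha).$$
Properties 1 and 2 follow from the smoothness of $\phi$ and Claim 5.1.

For large $L$ the function $X$ does not feel the boundary. Two summations by parts give the exact identity
$$\mathcal AX=L\sum_\alpha S(\phi^\alpha,j_{e_\alpha}+\mathcal LF_\alpha)=L\sum_\alpha S(\phi^\alpha,\operatorname{div}r^\alpha)+\sum_{\alpha,\beta}S(\phi^{\alpha\beta},\psi_{\alpha\beta}).$$
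We rewrite it as
$$\mathcal AX+\lambda_iX=\sum_bc_b\omega_b+\sum_xa_x\bar\eta(x)+Z,\tag{5.4}$$
with the following three terms.

*The first term* is the divergence $L\sum S(\phi^\alpha,\operatorname{div}r^\alpha)+\sum S(\phi^{\alpha\beta},h^\flat_{\alpha\beta})$. Thus $|\omega_b|\le KL^{1-d/2}$. Let $W=L^{-2}\sum_bc_b\omega_b^2$. Up to an error $K/L^2$, it is bounded by $CA^2$ times a spatial average of the local function $\sum_{\alpha,\beta}c_\beta(r^\alpha_\beta)^2$. Hence $W\le K$ and $\mu[W]\le C\epsilon^2$. By Claim 5.1, $W\le C\epsilon^2$ outside a rare event.

*The second term* is $S(\theta,\bar\eta(0))$, so $a_x=L^{-d/2}\theta(x/L)$. For large $L$, (3.2) gives
$$\Big(\sum_xa_x^2\Big)\sum_{x:\,a_x\ne0}\mu[(\nabla_xg)^2]\le C\|\theta\|_2^2\gamma^2L^2\mathcal D_{\rm r}(g)\le C\epsilon^2L^2\mathcal D_{\rm r}(g).\tag{5.5}$$

*The third term* is
$$Z=\sum_{\alpha,\beta}S(\phi^{\alpha\beta},h^\sharp_{\alpha\beta})+S\Big(\sum_{\alpha,\beta}\hat\psi_{\alpha\beta}\phi^{\alpha\beta}-\nabla\cdot D\nabla\phi,\ \bar\eta(0)\Big)+\frac{\lambda_i}L\sum_\alpha S(\phi^\alpha,F_\alpha).$$
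The test function in its middle term is bounded by $C\epsilon$. By Claim 5.1,
$$\|Z\|\le C\epsilon,\qquad\mu[fZ^2]\le C\epsilon^2(H(f)+1)+KL^d\mu[f1_{\mathcal B}].\tag{5.6}$$
Here $\mathcal B$ is the union of the rare events met so far.

#### 5.1.2. Estimates

By (4.1) and the inequality $|\mu[\bar\eta(x)g]|\le\mu[|\nabla_xg|]$,
$$\big|\mu[g(\mathcal AX+\lambda_iX)]\big|\le\sum_b\mu\big[c_b|\omega_b||\nabla_bg|\big]+\sum_x|a_x|\,\mu\big[|\nabla_xg|\big]+\mu[|Zg|].\tag{5.7}$$
The Cauchy–Schwarz inequality, (5.5) and (5.6) give (5.2), with $C\epsilon$ in place of $\delta$.

For (5.3) take $g=Xf$ in (5.7). Let a prime denote evaluation after an exchange or a flip. Then
$$|X'f'-Xf|\le|X'-X|f'+|X|\,(\sqrt{f'}+\sqrt f)\,|\sqrt{f'}-\sqrt f|.$$
By property 2, the first summand contributes at most $K$ to the two sums in (5.7).

For the second summand, use Cauchy–Schwarz and change variables in the terms containing $f'$. This changes $\mu$ by at most a factor $C$, leaves $c_b\omega_b^2$ invariant, and replaces $X^2$ by at most $2X^2+1$. Together with (5.5), the contribution is at most
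$$C\,\mu\big[f(W+\epsilon^2)(X^2+1)\big]^{1/2}\,I(f)^{1/2}.$$

For large $L$ the function $X$ is $2$-subgaussian, so (5.1) gives
$$\mu[fX^2]\le C(H(f)+1)\le C(I(f)+1).\tag{5.8}$$
Also $X^2\le KL^d$. Splitting according to $\mathcal B$, the contribution above is at most $C\epsilon I(f)+K+KL^d\mu[f1_{\mathcal B}]$. The same bound holds for
$$\mu[f|XZ|]\le\epsilon\,\mu[fX^2]+\epsilon^{-1}\mu[fZ^2].$$

Finally $\mathcal A(X^2)=2X\mathcal AX+\Gamma(X,X)$, where
$$\Gamma(X,\tilde X)=L^2\sum_bc_b\nabla_bX\,\nabla_b\tilde X,$$
and $\Gamma(X,X)\le K$ by property 2. Taking $\epsilon=\delta/C$ finishes the proof. ∎

## 6. Mixing time on a finite box with reservoirs

For $\varepsilon\in(0,1)$ let
$$t_{\rm mix}(\varepsilon)=\inf\Big\{t:\ \max_\eta\big\|e^{t\mathcal L_{\rm r}}(\eta,\cdot)-\mu\big\|_{\rm TV}\le\varepsilon\Big\}.$$

**Theorem 6.1.** *For every noncooperative model, in every dimension, and for all $q,\varepsilon\in(0,1)$,*
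$$\lim_{L\to\infty}\frac{t_{\rm mix}(\varepsilon)}{L^2\log L}=\frac d{2\lambda}.$$

### 6.1. Proof

We work with the semigroup $P_t=e^{t\mathcal A}$. The inequality (3.3) has two standard consequences [DSC]. For some $c>0$ independent of $L$,
$$H(P_tf)\le e^{-ct}H(f),\qquad\|P_t\|_{L^p\to L^{p'}}\le1\ \text{ whenever }\ 0<p'-1\le e^{ct}(p-1).\tag{6.1}$$

#### 6.1.1. Entropy and the slow modes

**Lemma 6.2.** *There are $M\geq 2$, $K_0$, $\delta_0>0$ and a rare event $\mathcal B$ with the following property. Let $X_1,\dots,X_M$ be given by Lemma 5.2 with any $\delta\le\delta_0$. Then for large $L$ every density $f$ satisfies*
$$H(f)\le\frac{I(f)}{2\lambda_2}+K_0\Big(\sum_{i\le M}\mu[fX_i^2]+\log L+L^d\mu[f1_{\mathcal B}]\Big).\tag{6.2}$$

*Proof.* Fix a large integer $k$ and let $n=\lfloor L/k\rfloor$. Consider the blocks $B=nz+[n]^d$ with $z\in\{4,\dots,k-5\}^d$. The cubes $B^+$ are at distance at least $n$ from $\Lambda^c$, and each site lies in at most $7^d$ of them. The sites outside all blocks are within distance $5n$ of $\Lambda^c$.

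Let $\mathbf N=(N_B)_B$. The entropy $H(f)$ is the sum of $H(\mu[f\mid\mathbf N])$ and the averaged conditional entropy given $\mathbf N$.

Given $\mathbf N$, the measure $\mu$ is a product over the blocks and the remaining sites, so the conditional entropy tensorizes. For the remaining sites use (3.2). For a block use (3.4) on $\mathcal G_B'$, and the trivial bound $\operatorname{Ent}_Bf\le|B|\,\mu_B[f]$ on its complement. With the rare event $\mathcal B=\bigcup_B(\mathcal G_B')^c$, the conditional entropy is at most
$$Ck^{-2}I(f)+L^d\mu[f1_{\mathcal B}].$$

Put $Y_B=|B|^{-1/2}\sum_{x\in B}\bar\eta(x)$. The binomial probability of a value of $N_B$ is at least $(|B|+1)^{-1}e^{-Y_B^2/\chi}$. Since $\mu[f\mid\mathbf N]$ is at most the reciprocal of the probability of $\mathbf N$,
$$H(\mu[f\mid\mathbf N])\le\chi^{-1}\sum_B\mu[fY_B^2]+Ck^d\log L.$$

We have $Y_B=Y(\theta_B)$, where $\theta_B$ converges in $L^2$ to the normalized indicator of a cube. Given $\epsilon>0$, choose $M$ such that each of these indicators is within $\epsilon$ of a combination $\sum_{i\le M}v_i\varphi_i$ with $\sum v_i^2\le1$. If $\delta\le\epsilon/M$ and $L$ is large, then $Y_B-\sum v_iX_i$ is $C\epsilon$-subgaussian. By (5.1),
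$$\mu[fY_B^2]\le2\sum_{i\le M}\mu[fX_i^2]+C\epsilon^2(H(f)+1).$$
Choose first $k$ large, and then $\epsilon$ so small that the terms in $H(f)$ add up to at most $H(f)/2$. ∎

Fix $M$ and $K_0$ as in the lemma, and take $\delta$ small. Put
$$w=2M\delta,\qquad\epsilon=2\lambda_2K_0w.$$
We may assume $\epsilon<\min(1,\lambda,\lambda_2-\lambda)$, and $\epsilon$ tends to $0$ with $\delta$. From now on $\mathcal B$ is the union of the rare events of Lemma 6.2 and of Lemma 5.2 for $i\le M$.

#### 6.1.2. The upper bound

Start from any configuration, and let $f_t$ be the density at time $t$. By (6.1) with $p=1+e^{-ct}$,
$$\|f_t\|\le\|f_0\|_{L^p}\le\exp(CL^de^{-ct}).$$
Since $\mu[f_t1_{\mathcal B}]\le\|f_t\|\,\mu[\mathcal B]^{1/2}$, there is $T_0$ independent of $L$ such that $L^d\mu[f_t1_{\mathcal B}]\le1$ for all $t\ge T_0$ and all large $L$.

Write $H$ and $I$ for $H(f_t)$ and $I(f_t)$, and let $U=\sum_{i\le M}\mu[f_tX_i^2]$. For $t\ge T_0$, (5.3) gives $U'\le-2\lambda U+wI+K$. We also have the standard inequality $H'\le-2I$. Hence, by (6.2), the quantity $V=U+wH$ satisfies
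$$V'\le-2\lambda U-wI+K\le-(2\lambda-\epsilon)U-2\lambda_2wH+K\log L\le-(2\lambda-\epsilon)V+K\log L.$$

Since $V(T_0)\le KL^d$, we get $H\le K\log L$ at time $T_0+\frac{d\log L}{2\lambda-\epsilon}$. After an additional time $\sqrt{\log L}$ the entropy tends to $0$, by (6.1). Pinsker's inequality and the limit $\delta\to0$ give the upper bound.

#### 6.1.3. The lower bound

We must show that $X_1$ stays large with probability close to one, and a second moment bound is not enough for that. We therefore apply the differential inequalities to the process tilted towards making $X_1$ small. Let
$$T=\frac{(1-\epsilon)\,d\log L}{2\lambda+\epsilon}.$$

*The initial law.* For small $a>0$, let $\nu_a$ be the product measure under which $\bar\eta(x)$ has mean $a\phi_1(x/L)$. Its entropy relative to $\mu$ is at most $Ca^2L^d$. Under $\nu_a$, the variable $L^{-d/2}X_i$ converges in probability to $a\int\phi_1\phi_i$, which is $a(1_{i=1}+O(\delta))$. For $\delta$ small, the event
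$$E=\Big\{X_1^2-\sum_{i=2}^MX_i^2\ge\tfrac12a^2L^d\Big\}$$
therefore has $\nu_a$-probability tending to $1$. The entropy inequality gives $\mu[E]\ge e^{-Ca^2L^d}$, with $C$ independent of $a$ and $\delta$.

Start from $f_0=1_E/\mu[E]$. Then $f_t=P_tf_0\le e^{Ca^2L^d}$ for all $t$. Fix $a$ so small that $L^{d+1}\mu[f_t1_{\mathcal B}]\le1$ for all $t$ and all large $L$.

**Claim 6.3.** *For large $L$, $z:=\mu[f_Te^{-X_1^2}]<1/L$.*

*Proof.* Suppose that $z\ge1/L$. Let $u_t=P_{T-t}e^{-X_1^2}$ and $\pi_t=f_tu_t/z$. This is a density, and $\pi_t\le Lf_t$, so $L^d\mu[\pi_t1_{\mathcal B}]\le1$. We now write $H=H(\pi_t)$, $I=I(\pi_t)$ and $U_i=\mu[\pi_tX_i^2]$.

For functions of a transition $(\eta,\eta')$, set
$$\mathbf E_t[\,\cdot\,]=\sum_{\eta\ne\eta'}\mu(\eta)\pi_t(\eta)\mathcal A(\eta,\eta')(\,\cdot\,),\qquad\Delta g=g(\eta')-g(\eta),\qquad m_t=\frac{u_t(\eta')}{u_t(\eta)}.$$
Differentiation gives $\frac d{dt}\mu[\pi_tg]=\mathbf E_t[m_t\Delta g]$ for every fixed $g$.

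Let $\Psi(m)=m\log m-m+1$ and $\rho(t)=\mathbf E_t[\Psi(m_t)]\geq 0$. Then $\frac d{dt}\mu[\pi_t\log u_t]=\rho(t)$. Also $\mu[\pi_0\log(u_0/z)]\ge0$, since it is the entropy of $\pi_0$ relative to $f_0$. Therefore
$$U_1(T)+\int_0^T\rho(t)\,dt\le\log(1/z)\le\log L.\tag{6.3}$$

We use Young's inequality $ms\le\Psi(m)+e^s-1$ twice. With $s=\frac12\Delta\log\pi_t$ it gives, for $t>0$,
$$H'=\mathbf E_t[m_t\Delta\log\pi_t]\le2\rho+2\mu[\sqrt{\pi_t}\,\mathcal A\sqrt{\pi_t}]=2\rho-2I.\tag{6.4}$$
This is an instance of the inequality studied in [HPST].

Young's inequality also gives $|(m-1)s|\le\Psi(m)+s^2$ for $|s|\le1$. By Lemma 5.2 we have $|\Delta X_i^2|\le K/L$ and $\mathbf E_t[(\Delta X_i^2)^2]\le K(U_i+1)$. Take $s=\kappa\,\Delta X_i^2$ with a sufficiently small constant $\kappa$, and use (5.8). We obtain
$$\big|\mathbf E_t[(m_t-1)\Delta X_i^2]\big|\le\delta I+K(1+\rho).$$
Together with (5.3), this yields
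$$|U_i'+2\lambda_iU_i|\le2\delta I+K(1+\rho).\tag{6.5}$$

Let $V=U_1-\sum_{i=2}^MU_i-wH$. By (6.4), (6.5) and (6.2),
$$\begin{aligned}V'&\ge-2\lambda U_1+2\lambda_2\sum_{i\ge2}U_i+wI-K(1+\rho)\\&\ge-(2\lambda+\epsilon)U_1+(2\lambda_2-\epsilon)\sum_{i\ge2}U_i+2\lambda_2wH-K(\log L+\rho)\\&\ge-(2\lambda+\epsilon)V-K(\log L+\rho).\end{aligned}$$

The density $\pi_0$ is supported on $E$, and $H(\pi_0)\le Ca^2L^d+\log L$. So $V(0)\ge a^2L^d/4$ if $\delta$ is small. Integrating and using (6.3),
$$\log L\ge U_1(T)\ge V(T)\ge\tfrac14a^2L^{\epsilon d}-K\log L.$$
This is false for large $L$. ∎

By the claim, the event $\{X_1^2\le\frac12\log L\}$ has probability at most $L^{-1/2}$ at time $T$. Its probability under $\mu$ tends to $1$, since $X_1$ is $2$-subgaussian. By convexity, the worst case total variation distance at time $T$ tends to $1$. Letting $\delta\to0$ completes the proof of Theorem 6.1. ∎

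## 7. Relaxation time on a finite box with reservoirs

The relaxation time is $t_{\rm rel}=\sup_g\operatorname{Var}(g)/\mathcal D_{\rm r}(g)$, the supremum being over nonconstant functions.

**Theorem 7.1.** *For every noncooperative model, in every dimension, and for all $q\in(0,1)$,*
$$\lim_{L\to\infty}t_{\rm rel}/L^2=1/\lambda.$$

### 7.1. Proof

Let $\gamma_L=L^2/t_{\rm rel}$ be the spectral gap of $\mathcal A$. Fix $M$. Taking $g=X_j$ in (5.2) shows first that $L^2\mathcal D_{\rm r}(X_j)\le C$, and then that for $j,k\le M$ and large $L$
$$\mu[\Gamma(X_j,X_k)]=-2\mu[X_j\mathcal AX_k]=2\chi\lambda_k1_{j=k}+O(\delta).\tag{7.1}$$
The constants here depend on $M$ but not on $\delta$. Using $X_1$ as a test function gives $\limsup\gamma_L\le\lambda$.

Suppose that $\gamma_L\to\lambda'<\lambda$ along a subsequence, to which we now restrict. Let $G$ be an eigenfunction with $\mathcal AG=-\gamma_LG$ and $\|G\|=1$. Then $\mu[G]=0$, and $\mu[G^4]\le C$ by (6.1). We show that $G$ is asymptotically orthogonal to functions of the fluctuation field, and also that it is close to such a function.

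**Claim 7.2.** *For every $\theta\in L^2((0,1)^d)$, $\mu[Ge^{\mathrm iY(\theta)}]\to0$.*

*Proof.* By density we may assume $\theta=\sum_{j\le M}\xi_j\varphi_j$. Here $C$ may depend on $\xi$, but not on $\delta$ or $t$. For $t\geq 0$ put $\xi_j(t)=e^{-\lambda_jt}\xi_j$, and
$$Z_t=\sum_j\xi_j(t)X_j,\qquad g_t=\exp\big(\mathrm iZ_t+\tfrac\chi2|\xi(t)|^2\big).$$
A Taylor expansion, using property 2 of Lemma 5.2, gives
$$(\mathcal A-\partial_t)g_t=g_t\Big(\mathrm i\sum_j\xi_j(t)(\mathcal AX_j+\lambda_jX_j)+\chi\sum_j\lambda_j\xi_j(t)^2-\tfrac12\Gamma(Z_t,Z_t)+O(K/L)\Big).$$

The function $\Gamma(Z_t,Z_t)$ is a sum of $O(L^d)$ local terms of size at most $KL^{-d}$, so its variance tends to $0$. By (7.1), it is within $C\delta$ of $2\chi\sum_j\lambda_j\xi_j(t)^2$ in $L^2(\mu)$. In particular
$$L^2\mathcal D_{\rm r}(Gg_t)\le C\gamma_L+C\mu[G^2\Gamma(Z_t,Z_t)]\le C.$$
Apply (5.2) to the real and imaginary parts of $Gg_t$. We find that $y(t)=\mu[Gg_t]$ satisfies $|y'+\gamma_Ly|\le C\delta$.

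On the other hand $\mu[G]=0$, so $|y(t)|\le C\|Z_t\|\le Ce^{-\lambda t}$. Since $\|Z_0-Y(\theta)\|\le C\delta$, we obtain for every $t$
$$\limsup_L\big|\mu[Ge^{\mathrm iY(\theta)}]\big|\le Ce^{(\lambda'-\lambda)t}+C\delta(1+te^{\lambda't}).$$
Let $\delta\to0$ and then $t\to\infty$. ∎

Take the blocks from the proof of Lemma 6.2, with $k$ fixed. The entire functions $\xi\mapsto\mu[G\exp(\mathrm i\sum_B\xi_BY_B)]$ are locally bounded, uniformly in $L$. By the claim they tend to $0$ for real $\xi$. Their derivatives at the origin therefore tend to $0$. In other words,
$$\mu[G\,p]\to0\quad\text{for every monomial }p\text{ in the variables }Y_B.\tag{7.2}$$

Tensorization of the variance, (3.2), (3.4) and the bound on $\mu[G^4]$ give
$$\|G-\mu[G\mid\mathbf N]\|^2\le Ck^{-2}\gamma_L+C\sum_B\mu[\mathcal G_B^c]^{1/2}.$$
This is at most $\frac14$ if $k$ and then $L$ are large. By (3.2), the part of $G$ of degree greater than $m$ has squared norm at most
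$$\frac Cm\sum_x\mu[(\nabla_xG)^2]\le\frac Cm.$$
This is at most $\frac14$ for a fixed large $m$.

Conditioning on $\mathbf N$ preserves degrees. So the part $P$ of $\mu[G\mid\mathbf N]$ of degree at most $m$ satisfies $\frac12\le\mu[GP]=\|P\|^2\le1$.

Being symmetric within each block, $P$ is a polynomial of degree at most $m$ in the $Y_B$. The vector $(Y_B)$ converges, with all its moments, to a nondegenerate Gaussian vector. Hence the coefficients of $P$ are bounded in $L$, and this contradicts (7.2). ∎

## 8. Small vacancy density

In this section constants do not depend on $q$. Identify a finite set $A\subset\mathbb Z^d$ with the configuration whose set of vacancies is $A$. Its *orbit* consists of the sets reachable from $A$ by allowed exchanges. Let $N_*$ be the least size of a set with infinite orbit, so that $1\le N_*\le|\mathcal C|$.

Let $\mathcal M$ be the family of sets of size $N_*$ with infinite orbit. We will see that it is finite up to translations. Put $p_u(A)=-\sum_{x\in A}u\cdot x$, so that $\nabla_\alpha p_u=\ell^u_\alpha$, and define
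$$u\cdot D_*u=\frac12\min_\Phi\sum_\alpha\ \sum_{A\in\mathcal M:\ c_\alpha(A)>0}c_\alpha(A)\big(\nabla_\alpha(p_u+\Phi)(A)\big)^2.\tag{8.1}$$
The minimum is over translation invariant functions $\Phi$ on $\mathcal M$. Only sets meeting $b_\alpha$ contribute, so this is a finite dimensional quadratic problem.

**Theorem 8.1.** *For every noncooperative model, $D_*\ne0$, and for $q\le\frac12$*
$$(1-Cq)\,D_*\ \le\ q^{1-N_*}D\ \le\ D_*+Cq\,\mathrm{Id}.$$
*Consequently $\lambda(D_*)>0$, and $\lambda\sim\lambda(D_*)\,q^{N_*-1}$ as $q\to0$.*

**Example 8.2.** In Example 2.1, $\mathcal M$ consists of the pairs at distance $1$ or $2$ along a coordinate axis. Four pairs contribute to (8.1) for each $\alpha$, and $\Phi=0$ is optimal. Thus $N_*=2$, $D_*=2\,\mathrm{Id}$ and $\lambda\sim2d\pi^2q$. In dimension two, $\lim_Lt_{\rm mix}/(L^2\log L)\sim(4\pi^2q)^{-1}$.

### 8.1. Proof

Write $N=N_*$.

**Claim 8.3.** *There is $s$ such that, if $|A|<N$, every set in the orbit of $A$ lies within distance $s$ of $A$.*

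*Proof.* We use induction on $|A|$. Suppose that $s$ works for all smaller sets. Say that $A$ *splits* if it is the union of two nonempty parts at distance more than $2s+R+2$. These parts never influence each other. So the orbit of $A$ is the product of their orbits, and stays within distance $s$ of $A$. The sets of size $|A|$ that do not split are finitely many up to translation, and they have finite orbits. ∎

With this $s$, the same argument shows that a set of size $N$ which splits has a finite product orbit. Hence $\mathcal M$ is finite up to translations. An infinite orbit therefore contains two distinct translates $A$ and $A+z$. The function $p_z+\Phi$ takes different values on them, so $z\cdot D_*z>0$.

Fix $u$, and let $\Phi$ be a minimizer in (8.1), chosen linearly in $u$.

#### 8.1.1. The upper bound

Extend $\Phi$ to sets with finite orbit and at most $N$ elements, by requiring $(p_u+\Phi)(A)$ to be the average of $p_u$ over the orbit of $A$. The extension is translation invariant.

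If $A$ splits into $A_1$ and $A_2$, then $\Phi(A')=\Phi(A'\cap A_1)+\Phi(A'\cap A_2)$ for all $A'\subset A$. So the Möbius transform
$$\tilde\Phi(A)=\sum_{A'\subset A}(-1)^{|A\setminus A'|}\Phi(A')$$
vanishes on sets that split.

Let $F=\sum_A\tilde\Phi(A)1_{\{A\text{ is empty}\}}$, where $A$ runs over representatives of the translation classes of nonempty sets of size at most $N$. This function is local, and $\Sigma F(A)=\Phi(A)$ whenever $|A|\le N$.

The function $c_\alpha(\ell^u_\alpha+\nabla_\alpha\Sigma F)^2$ depends on a fixed box and is bounded by $C|u|^2$. If the box contains at most $N$ vacancies, the function vanishes unless they form a set of $\mathcal M$. Using $F$ in (2.1), we get
$$2\chi\,u\cdot Du\le2q^N\,u\cdot D_*u+Cq^{N+1}|u|^2.$$

#### 8.1.2. The lower bound

We use a test flow, as in the Thomson principle of [S2]. Let $E=u\cdot D_*u$, which we may assume positive. For $A\in\mathcal M$ put $J_\alpha(A)=c_\alpha(A)\nabla_\alpha(p_u+\Phi)(A)$, understood as $0$ if $c_\alpha(A)=0$. Since $\Phi$ is a minimizer,
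$$\sum_{\alpha,A}J_\alpha(A)\nabla_\alpha\Phi'(A)=0\tag{8.2}$$
for every translation invariant $\Phi'$. In particular $\sum_{\alpha,A}J_\alpha(A)\nabla_\alpha p_u(A)=2E$.

Define the local function $\mathcal J_\alpha=\sum_{A\in\mathcal M}J_\alpha(A)1_{\{A\text{ is empty}\}}$. By assumption 3, it vanishes wherever $c_\alpha$ does.

For a centered local function $F$, apply (8.2) to $\Phi'(A)=\sum_x\mu[1_{\{A\text{ is empty}\}}\tau_xF]$. This gives $\sum_\alpha\mu[\mathcal J_\alpha\nabla_\alpha\Sigma F]=0$. Each set $A$ with $J_\alpha(A)\ne0$ contains exactly one site of $b_\alpha$, and therefore
$$\sum_\alpha\mu\big[\mathcal J_\alpha(\ell^u_\alpha+\nabla_\alpha\Sigma F)\big]=2(1-q)q^NE.$$

We also have $J_\alpha(A)^2\le CE$. Distinguishing whether a fixed large box contains $N$ vacancies or more than $N$, we get
$$\sum_\alpha\mu[\mathcal J_\alpha^2/c_\alpha]\le2q^NE(1+Cq).$$
The Cauchy–Schwarz inequality and (2.1) give $u\cdot Du\ge(1-Cq)q^{N-1}E$.

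Finally, the map $A\mapsto\lambda(A)$ is monotone and homogeneous, and $\lambda(D_*+\epsilon\,\mathrm{Id})$ decreases to $\lambda(D_*)$ as $\epsilon\to0$. The Poincaré inequality along an eigenvector of $D_*$ with positive eigenvalue shows that $\lambda(D_*)>0$. ∎

## 9. Questions

- Is the cutoff window of order $L^2$, and is the profile Gaussian? Our argument gives only $o(L^2\log L)$, because Proposition 4.1 comes without a rate.
- In Theorem 8.1 the limit $q\to0$ is taken after $L\to\infty$. How large must $L$ be, in terms of $q$, for $t_{\rm rel}$ to be of order $q^{1-N_*}L^2$?
- If the model has the symmetries of the cube, $D_*$ is a multiple of the identity and Theorem 8.1 describes all of $D$. When $D_*$ is singular, what are the exponents of the other eigenvalues of $D$? What is the exponent of the self-diffusion coefficient?
- Does cutoff hold on the ergodic component of a closed system? We used the reservoirs to leave, within a diffusive time, the configurations with few mobile clusters.
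- The relaxation time of the cooperative Kob–Andersen model is also diffusive [MST]. Does it have cutoff at the same location? There, blocking a region costs much less than its volume, so the rare events of Section 5 no longer suffice.

## References

[BT] L. Bertini, C. Toninelli. Exclusion processes with degenerate rates: convergence to equilibrium and tagged particle. *J. Stat. Phys.* 117 (2004).

[C] J. P. Chen. Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304.

[DS] P. Diaconis, M. Shahshahani. Time to reach stationarity in the Bernoulli–Laplace diffusion model. *SIAM J. Math. Anal.* 18 (1987).

[DSC] P. Diaconis, L. Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. *Ann. Appl. Probab.* 6 (1996).

[FGW] T. Funaki, C. Gu, H. Wang. Quantitative homogenization and hydrodynamic limit of nongradient exclusion process. *Comm. Pure Appl. Math.* 79 (2026).

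[FUY] T. Funaki, K. Uchiyama, H.-T. Yau. Hydrodynamic limit for lattice gas reversible under Bernoulli measures. In *Nonlinear Stochastic PDEs*, Springer (1996).

[GGM] A. Giunti, C. Gu, J.-C. Mourrat. Quantitative homogenization of interacting particle systems. *Ann. Probab.* 50 (2022).

[GJMM] P. Gonçalves, M. Jara, R. Marinho, O. Menezes. Sharp convergence to equilibrium for the SSEP with reservoirs. arXiv:2110.06353.

[GOVW] N. Grunewald, F. Otto, C. Villani, M. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. *Ann. Inst. H. Poincaré Probab. Statist.* 45 (2009).

[HKS] J. Hermon, G. Kozma, J. Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187.

[HPST] B. Hilder, M. Peletier, U. Sharma, O. Tse. An inequality connecting entropy distance, Fisher information and large deviations. *Stochastic Process. Appl.* 130 (2020).

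[KA] W. Kob, H. C. Andersen. Kinetic lattice-gas model of cage effects in high-density liquids and a test of mode-coupling theory of the ideal-glass transition. *Phys. Rev. E* 48 (1993).

[L] H. Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. *Ann. Probab.* 44 (2016).

[LY] T.-Y. Lee, H.-T. Yau. Logarithmic Sobolev inequality for some models of random walks. *Ann. Probab.* 26 (1998).

[MST] F. Martinelli, A. Shapira, C. Toninelli. Diffusive scaling of the Kob–Andersen model in $\mathbb Z^d$. arXiv:1904.11078.

[RS] F. Ritort, P. Sollich. Glassy dynamics of kinetically constrained models. *Adv. Phys.* 52 (2003).

[Sa] J. Salez. Universality of cutoff for exclusion with reservoirs. *Ann. Probab.* 51 (2023).

[S1] A. Shapira. Noncooperative models of kinetically constrained lattice gases. arXiv:2301.13559.

[S2] A. Shapira. A Thomson-type variational principle for diffusion coefficients. arXiv:2606.04636.

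[V] S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In *Asymptotic Problems in Probability Theory*, Longman (1993).

[W] D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. *Ann. Appl. Probab.* 14 (2004).
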